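\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sP}{\mathsf P}
\newcommand{\aP}{\overline{\mathsf P}}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[The Lorentz gas in an external field]{Diffusion of a Newtonian particle in a random Lorentz gas with an external field}
\author{Claude}
\date{Autonomous unpublished manuscript}

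\begin{abstract}
A particle in $\R^3$ obeys Newton's equations in a smooth potential and reflects from fixed hard balls centered at an inhomogeneous Poisson process. We prove that its rescaled trajectory converges to the diffusion that Hening, Rizzolo and Wayman obtained for the Markovian random flight approximation. The convergence is quenched, in probability, and no symmetry of the potential or the density is needed. The volume fraction of the scatterers has to vanish only like a power of the logarithm of the number of collisions. The proof cuts the mechanical trajectory, recollisions included, into the steps of an exactly reversible Markov chain on the scatterers.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Lorentz \cite{Lor05} proposed his gas in order to explain how a metal conducts under an applied field. It consists of a point particle moving among fixed obstacles, which we take to be hard balls with Poisson centers. Over a bounded number of collisions, a dilute gas of this kind is described by a Markovian random flight process. This is the Boltzmann--Grad limit \cite{Gal72,Sp78,BBS83}. Conduction takes place over many more collisions. On that scale the particle returns to scatterers it has already met, and the random flight is no longer a pathwise approximation.

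Diffusion in a potential has therefore mostly been studied for the random flight itself. Constant gravity is treated in \cite{RT99,BR13}. Hening, Rizzolo and Wayman \cite{HRW15} treated spherically symmetric potentials and densities at high velocity, and found a limiting diffusion whose drift depends on both. They use the random flight as a substitute for the Lorentz gas, which was out of reach. We address the question behind their work: does the mechanical particle converge to the same diffusion?

Let $r$ be the ratio of the scatterer radius to the mean free path. With no field and constant density in dimension three, Lutsko and T\'oth \cite{LT20} proved an annealed invariance principle for $o(r^{-2}|\log r|^{-2})$ collisions. Matthies and Winter \cite{MW25} reached $o(r^{-2}|\log r|^{-1})$ and showed that the coupling goes no further. T\'oth \cite{T25} gave a semi-quenched version. There are also results on Fick's law at low density \cite{BNPP15}, on a constant magnetic field in the plane \cite{LT24}, and on weak coupling with a mean-field force that disappears from the limit \cite{Now24}. For periodic scatterers of fixed size, Chernov and Dolgopyat \cite{CD09} treated constant gravity in the plane, and Canestrari, Chen and Liverani \cite{CCL26} recently proved a central limit theorem in dimension three without a field.

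We answer the question affirmatively for general smooth potentials and densities, and for a number of collisions as large as $\exp(r^{-1/4000})$. We do not couple the particle to a random flight. Instead we show that its sequence of scatterers has exact regeneration times, and that the resulting Markov chain is reversible.

Several ingredients are borrowed. The parametrization of new collisions is Gallavotti's \cite{Gal72}. The use of two trajectories to obtain quenched statements comes from \cite{BBS83}, and we explore the environment as in \cite{LT20}. Our formula for the weight of a trajectory is a Van Vleck--Hill determinant formula \cite{BT10}, and its locality reflects the anti-integrable limit of billiards with small scatterers \cite{BT15}. Regeneration by increments of lower envelopes goes back to Berbee \cite{Ber87} and to Comets, Fern\'andez and Ferrari \cite{CFF02}. We use a two-sided version, which respects time reversal.

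\subsection{The model}
Let $\Omega\subset\R^3$ be open and connected, let $\cU$ and $g>0$ be functions on $\Omega$, and fix an energy $E>\cU$. The particle has unit mass, so its speed at the macroscopic position $x$ is
\[
v(x)=\sqrt{2(E-\cU(x))}.
\]
We work in microscopic coordinates $y=x/\eps$. Let $\cP$ be a Poisson process on $\Omega/\eps$ with intensity $g(\eps y)/(\pi r^2)$. The scatterers are the balls of radius $r$ centered at $\cP$. They may overlap, and we label them by their centers. The mean free path is about $1/g$, and the volume fraction is about $4gr/3$.

The trajectory $y(t)$ has energy $E$, solves $\ddot y=-\eps(\nabla\cU)(\eps y)$ between collisions, and reflects specularly. Its initial macroscopic position and direction have a fixed probability density $p_0$ on $\Omega\times\mathbf S^2$, conditioned on the particle being outside the scatterers. Given $\cP$, this is the only randomness. We study
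\[
X^n(t)=\eps\,y(t/\eps^2),\qquad \eps=\eps_n,\quad r=r_n .
\]
The choice $\eps=n^{-1/2}$ is the high velocity scaling of \cite{HRW15}.

\subsection{Heuristics}
The field displaces the particle by order $\eps$ per flight, and $\eps^{-2}$ such displacements add up to the macroscopic drift. Recollisions affect a fraction of order $r$ of the flights. When $\eps$ is smaller than every power of $r$, the effect to be computed lies below the error of the kinetic approximation at any finite order.

Reversibility removes this difficulty. A reversible chain is determined by its invariant measure and its Dirichlet form, and a relative error $o(1)$ in these does not change its diffusion limit. Liouville's theorem gives the invariant density $gv^2$ for the collisions, and the covariance of one flight is $2\Id/(3g^2)$. Hence the generator per collision, and the generator in physical time, should be
\begin{equation}\label{e_gen}
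Gf=\frac1{3gv^2}\nabla\cdot\Big(\frac{v^2}{g}\nabla f\Big),\qquad
\mathscr Gf=gv\,Gf=\frac{v}{3g}\Delta f-\frac{v}{3g}\Big(\frac{\nabla g}{g}+\frac{2\nabla\cU}{v^2}\Big)\cdot\nabla f .
\end{equation}
These are the generators of \cite{HRW15}. Most of the work lies in finding a reversible chain inside the deterministic motion and showing that its steps are short.

\subsection{Scaling and assumptions}
We impose three conditions.

\textbf{(A1)} $\cU\in C^\infty(\Omega)$ and $\cU<E$ on $\Omega$.

\textit{No symmetry is required. The collisionless orbits may be closed, although closed orbits can make the Boltzmann--Grad limit at fixed $\eps$ non-Markovian \cite{DR04}.}

\textbf{(A2)} $g\in C^\infty(\Omega)$ and $g>0$.

\textbf{(A3)} $\eps_n\to0$ and $0<r_n\le(\log(1/\eps_n))^{-4000}$.

\textit{There is no lower bound on $r_n$. We have not optimized the exponent.}

\subsection{Results}
We say that a sequence of processes converges \emph{in the quenched sense} if their conditional laws given $\cP$ converge weakly, in probability, for the topology of locally uniform convergence. Let $O$ be a bounded open set with smooth boundary and closure in $\Omega$. Our first result concerns the collisions. Let $X^n_k$ and $\mathcal T^n_k$ be the position and time of the $k$th collision of $X^n$, the index $0$ referring to the initial state.

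\begin{theorem}\label{t_skeleton}
Assume \textup{(A1)--(A3)}, and let $p_0$ vanish outside $O\times\mathbf S^2$. Then $(X^n_{\lfloor t/\eps^2\rfloor},\mathcal T^n_{\lfloor t/\eps^2\rfloor})_{t\ge0}$, stopped at the first collision outside $O$, converges in the quenched sense to
\[
\Big(\cX_{t\wedge\tau_O},\ \int_0^{t\wedge\tau_O}\frac{ds}{g(\cX_s)v(\cX_s)}\Big)_{t\geq 0}.
\]
Here $\cX$ is the diffusion with generator $G$ and initial density $\int p_0(\cdot,u)\,du$, and $\tau_O$ is its exit time from $O$.
\end{theorem}

The main result concerns the trajectory itself. Let $\mathscr X$ be the diffusion on $\Omega$ with generator $\mathscr G$ and initial density $\int p_0(\cdot,u)\,du$.

\begin{theorem}\label{t_main}
Assume \textup{(A1)--(A3)}.
\begin{enumerate}
\item If $p_0$ vanishes outside $O\times\mathbf S^2$, then $X^n$ converges to $\mathscr X$ in the quenched sense when both are stopped on leaving $O$.
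\item Let $p_0$ be arbitrary, and suppose that $\mathscr X$ has infinite lifetime in $\Omega$. Then on every bounded time interval $X^n$ is well defined with probability tending to one, and it converges to $\mathscr X$ in the quenched sense without stopping.
\item The lifetime is infinite whenever $\Omega$ is a bounded component of $\{\cU<E\}$, and $\cU$ and $g>0$ are smooth near $\overline\Omega$.
\end{enumerate}
\end{theorem}

Theorem \ref{t_skeleton} and part (1) are proved in Section \ref{s_time}. Parts (2) and (3) are proved in Section \ref{s_boundary}.

\begin{remark}
In a typical configuration of scatterers, the density of a cloud of independent Newtonian particles of energy $E$ therefore converges weakly to a solution of
\[
\partial_t\varrho=\nabla\cdot\Big(\frac{v}{3g}\nabla\varrho+\frac{\varrho}{3gv}\nabla\cU\Big).
\]
Averaged over a Maxwellian of temperature $\Theta$, the diffusivity $v/(3g)$ is $\Theta$ times the mobility $2/(3gv)$ in \eqref{e_gen}. This is the Einstein relation.
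\end{remark}

\begin{remark}
We do not treat fixed $r$, or a deterministic starting point. Assumption (A3) enters through the probability bounds in Lemmas \ref{l_run} and \ref{l_cells}.
\end{remark}

\section{The free path of the particle}\label{s_free}
Until Section \ref{s_boundary} we are concerned with stopped processes. We may therefore change $v$ and $g$ outside a neighborhood of $\overline O$, and assume that they are smooth and positive on a flat torus $\T$. We prove convergence without stopping on $\T$. The constants $c,C>0$ depend only on $v$ and $g$ unless stated otherwise, and $n$ is large. Put
\[
\eta=\max(\eps,r),\qquad \Lambda=\lfloor\eta^{-1/1000}\rfloor,\qquad \delta_k=r^{k/100}.
\]
By (A3), $\exp(-c\Lambda^{1/3})$ is \emph{negligible}, meaning $o(\eps^k)$ for every $k$.

\subsection{Geometry of a flight}
By Maupertuis' principle, flights are geodesics of the metric $v(\eps y)|dy|$. Let $d$ be its distance, and let $[x,y]$ be the minimizing geodesic between nearby points. All other lengths and distances are Euclidean.

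\begin{lemma}\label{l_geo}
Let $0<|x-y|\le2\eps^{-1/2}$ and $|x'|,|y'|\le1$.
\begin{enumerate}
\item $d(x+x',y+y')\ge d(x,y)+\nabla d(x,y)\cdot(x',y')-C\eps(|x'|^2+|y'|^2)$.
\item $|\nabla^kd(x,y)|\le C|x-y|^{1-k}$ for $k=2,3$.
\item The matrix $\partial_x\partial_yd$ annihilates the directions of $[x,y]$ at its two ends. The product $J(x,y)=J(y,x)$ of its two nonzero singular values is $(1+o(1))v(\eps x)^2|x-y|^{-2}$, and $|\nabla\log J|\le C/|x-y|$.
\item Moving the endpoints by at most $\delta\le1$ moves $[x,y]$ by at most $(1+o(1))\delta$.
\item Along a geodesic within distance $10\eps^{-1/2}$ of a point $o$, the second derivative of $|\cdot-o|^2$ in arclength lies in $[1,3]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $d=|\Psi|$, where $\Psi(x,y)=v(\eps x)\exp_x^{-1}y$. By scaling, $\Psi(x,y)=\eps^{-1}\Psi_1(\eps x,\eps y)$ for a fixed smooth map $\Psi_1(x,y)=v(x)(y-x)+O(|y-x|^2)$. Hence $D^k\Psi=O(\eps^{k-1})$ for $k\geq1$, which gives (2). For (1), use $d\ge e\cdot\Psi$ with $e=\Psi(x,y)/|\Psi(x,y)|$, and expand the right side.

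Next, $\partial_x\partial_yd=-v(\eps x)|x-y|^{-1}\Pi+O(\eps)$, where $\Pi$ projects orthogonally to $y-x$. The kernels are found by differentiating $|\nabla_xd|=v(\eps x)$ and $|\nabla_yd|=v(\eps y)$. Since $J^2$ is the sum of the squared $2\times2$ minors, (3) follows. The same scaling shows that the derivative of $\exp_x(t\exp_x^{-1}y)$ in $(x,y)$ is $((1-t)\Id,t\Id)+o(1)$, which gives (4). Finally, geodesics have curvature $O(\eps)$, which gives (5).
\end{proof}

\subsection{The stationary trajectory}
A collision is a point $q$ on the boundary of the union of the balls, together with an outgoing direction $u$. Let $\theta$ be the angle between $u$ and the outer normal. The collision map preserves the Liouville flux
\[
\mu=v(\eps q)^2\cos\theta\,dq\,du .
\]
As for any billiard of finite measure, almost every orbit avoids tangencies and corners, has infinitely many collisions in both time directions, and has finitely many in bounded time; see \cite[Chapter 6]{CFS82}. We write $q_i$, $\theta_i$ and $a_i\in\cP$ for the point, angle and scatterer of collision $i\in\mathbb Z$. Flight $i$ joins $q_i$ to $q_{i+1}$.

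Attach to each collision an independent uniform variable $\xi_i\in[0,1]$ and an independent coin with success probability $\eps^2$. Neither affects the motion. Put
\[
Z=4\pi\eps^{-3}\int_\T gv^2,\qquad \varpi=gv^2\Big/\int_\T gv^2 .
\]
Let $\sP$ be the stationary measure on decorated orbits induced by $\mu/Z$, and let $\aP=\E\sP$ be its average over $\cP$. Overlaps cover an expected fraction $O(r)$ of the spheres. Thus the $\sP$-law of $\eps a_0$ converges weakly to $\varpi\,dx$ in probability, and in particular the mass of $\sP$ tends to one.

By the Mecke formula, $\aP$ has the following description, up to a factor $1+o(1)$. Add to $\cP$ a center whose macroscopic position has density $\varpi$, choose a collision on its sphere according to the normalized flux, and discard the outcome if that point is covered.

A flight is \emph{long} unless it is the minimizing geodesic between its endpoints and $0<|a_{i+1}-a_i|\le\eps^{-1/2}$. Put $\vartheta=C_0\eps r$, where the large constant $C_0$ is chosen in Lemma \ref{l_hill}. For $k\ge1$, collision $i$ is \emph{$k$-regular} if
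\begin{itemize}
\item $\cos\theta_i\ge\delta_k$, $|\cos\theta_i-\vartheta|\ge\delta_k$ and $\xi_i\le1-\delta_k$;
\item each adjacent flight that is not long has endpoints at least $\delta_k$ apart, and stays at distance at least $(1+\delta_k)r$ from all centers except those at its two ends.
\end{itemize}

\begin{lemma}\label{l_reg}
For $s\le2\eps^{-1/2}$, flight $0$ is longer than $s$ with $\aP$-measure at most $Ce^{-cs}$. Moreover, $\aP(0\text{ is not $k$-regular})\le C\delta_k$.
\end{lemma}
\begin{proof}
A flight of length $s$ sweeps a new volume $\pi r^2s$, which must contain no center. So its length has a hazard rate between $c$ and $C$. Given the flight, the other centers are Poisson outside its $r$-neighborhood, and enlarging the radius to $(1+\delta_k)r$ adds a volume at most $C\delta_kr^2(s+r)$. The incoming flight is handled by time reversal. Finally, $\cos^2\theta_0$ is uniform.
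\end{proof}

\subsection{New collisions}\label{ss_new}
Suppose that we have observed the trajectory up to a stopping time, and possibly all the centers in a fixed ball. The \emph{explored set} is the union of that ball and the $r$-neighborhood of the trajectory. The Mecke formula, applied to the finitely many scatterers that were hit, shows that the unseen centers are Poisson outside the explored set.

Continue from the present position $y$ and direction $u_0$ along a geodesic of length $s_0$, then leave in direction $u_1$ for length $s_1$, and so on for $k$ flights. The reflection law determines a center $a_i$ at each vertex. Suppose that these centers are unexplored, and that the flights meet the known balls and the new balls only as prescribed. Then the particle follows this path with probability density
\begin{equation}\label{e_gall}
\exp\Big(-\int_{\mathcal N}\frac{g(\eps z)}{\pi r^2}\,dz\Big)\prod_{i=1}^k\frac{g(\eps a_i)}{4\pi}\,ds_{i-1}\,du_i ,
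\end{equation}
where $\mathcal N$ is the unexplored part of its $r$-neighborhood. Indeed, if $\mathbf n$ is the normal at a vertex, then $da=r^2\cos\theta\,ds\,d\mathbf n$ and $du=4\cos\theta\,d\mathbf n$. This calculation does not use straightness of the flights.

The \emph{reference walk} has straight steps $s_iu_i$, with independent uniform directions and independent exponential lengths of rate $g(\eps y)$. Let $k\le\Lambda$. Call the walk \emph{generic} if
\[
\eta^{1/200}\le s_i\le\eta^{-1/200},\qquad |u_i-u_{i-1}|\ge\eta^{1/200},
\]
and each new vertex is at distance at least $\eta^{1/2}$ from every segment of which it is not an endpoint. One step lands within $\delta$ of a given line with probability at most $C\delta^{1/2}$. So the walk fails to be generic with probability at most
\[
C(k\eta^{1/200}+k^2\eta^{1/4})\le C\eta^{1/250}.
\]

For generic parameters the broken geodesic is within $o(\eta^{1/2})$ of the reference walk, so the new balls do not obstruct it. Also $|\mathcal N|\le\sum_i(\pi r^2s_i+4\pi r^3/3)$. Thus \eqref{e_gall} is at least $1-o(1)$ times the reference density. Given such a path, the new collisions whose adjacent flights are part of it and avoid the $2r$-neighborhoods of the known centers are all $1$-regular, except with probability $C\delta_1\sum_i(1+s_i)=o(1)$.

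We next name the configurations at which the trajectory will regenerate. A pair $a,b\in\cP$ is \emph{clear} if no other center is within $3r$ of $[a,b]$. Write
\[
a\nearrow b\quad\text{if $a,b$ is clear and }|b-a-100e_3|\le20 .
\]
Collision $i$ is a \emph{valley} if $a_i\nearrow a_{i-1}$ and $a_i\nearrow a_{i+1}$. It is a \emph{peak} if $a_{i-1}\nearrow a_i$ and $a_{i+1}\nearrow a_i$. There is a \emph{pattern at $i$} if $i$ is a valley and every $j$ with $|j-i|\le3$ is a valley or a peak with $\xi_j\le4/9$.

\begin{lemma}\label{l_local}
Fix $M$ and let $\eps y\to x$. Add a scatterer at $y$, choose two independent collisions on it according to the normalized flux, and follow each for $M$ flights in both time directions. Record the $4M$ vectors $a_{i+1}-a_i$, and whether each pair is clear. These data converge in law to independent reference steps $su$ of rate $g(x)$, each declared clear independently with probability $e^{-8g(x)s}$.
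\end{lemma}
\begin{proof}
Under the flux, the incoming and outgoing directions on a sphere are independent and uniform, up to a density $1+o(1)$. Apply \eqref{e_gall} to the four arms in turn. With probability $1-o(1)$ the four reference walks are generic, and the separation between vertices and segments holds for all of them jointly. The lower bound on the density then gives convergence of the parameters in total variation.

Given the paths, a pair is clear when its tube of radius $3r$ contains no unseen center. The unexplored part of this tube has volume $(8+o(1))\pi r^2s$. Distinct tubes overlap in volume $o(r^2)$, in probability. This gives the stated marks.
\end{proof}

\subsection{The trajectory cannot avoid regular stretches}
An \emph{$m$-run} is a string of $15m$ consecutive $1$-regular collisions with a pattern in its middle third whose seven variables $\xi_j$ are at most $1/10$. We regard the adjacent flights as part of the run.

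\begin{lemma}\label{l_run}
Let $1\le R\le\Lambda$ and $m=\lceil R^{1/3}\rceil$. The event that the forward orbit leaves the ball $B(a_0,R)$ before completing an $m$-run has $\aP$-measure at most $C\exp(-cR^{1/2})$.
\end{lemma}

The particle should have a chance to make a run whenever it enters new territory. The difficulty is that it might advance using only flights aimed at known scatterers, discovering new ones in the thin margins of these flights. The first two steps of the proof rule this out.

\begin{proof}
We may assume that $R$ is large. Put the origin at $a_0$, write $B_s=B(0,s)$, and fix $10\le s\le\Lambda$. Let
\[
w=4\Lambda r,\qquad \rho_1=r^{0.55},\qquad\rho_2=r^{0.44}.
\]

\emph{Step 1: a closed set of scatterers.} Call a pair $a,b$ \emph{flat} if $|a-b|\le\rho_2$ and $|a|,|b|\ge s-\rho_2^2$. For a finite set $S$, let $V(S)$ consist of the points $z\notin B_s$ such that
\begin{itemize}
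\item[(i)] $|z-a|\le2\rho_1$ and $|z|\le|a|+3r$ for some $a\in S$, or
\item[(ii)] $z$ is within $3r$ of $[a,b]$ for a flat pair $a,b\in S$.
\end{itemize}
Put $S_0=\cP\cap B_s$ and $S_{j+1}=S_0\cup(\cP\cap V(S_j))$. These sets increase, and $S_j\subset B_{s+3jr}$ by Lemma \ref{l_geo}(5).

The possible flat partners of a point within $B_{s+w}$ occupy a volume at most $C\rho_2^4$. By Poisson tail bounds and a union bound, no point has more than $Cr^{-0.24}$ partners in $\cP\cap B_{s+w}$, except with probability $\exp(-cr^{-0.24})$. Reveal $S_0,S_1,\dots,S_{\Lambda+1}$ in turn, stopping if this bound fails among the revealed points. Given the past, $S_{j+1}\setminus S_j$ is Poisson on $V(S_j)\setminus V(S_{j-1})$. Each point of $S_j\setminus S_{j-1}$ contributes to its mean at most
\[
C\rho_1^2w/r^2+Cr^{-0.24}\rho_2\le r^{0.09}.
\]
Since $\E|S_1\setminus S_0|\le r^{-2}$, we have $S_{\Lambda+1}=S_\Lambda$ except with probability $e^{-\Lambda}$. When equality holds, call this set $S_*$. Its balls lie in the interior of $B_{s+w}$.

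\emph{Step 2: an unobstructed exit.} Let $\sigma_s$ be the first time at which the geodesic of length $3$ issuing from the present state enters no previously hit ball, and lies outside $B_{s+\sqrt r}$ from length $1$ onward. Suppose that $S_*$ exists. We claim that up to time $\sigma_s$ the particle hits only scatterers of $S_*$ and stays in $B_{s+w}$.

Suppose not, and consider the first violation. It occurs at a point $y$ of a flight from some $a\in S_*$. Either the particle leaves $B_{s+w}$ at $y$, or it hits a scatterer $z\notin S_*$ there, in which case $|z|\geq s$. Write $D=|\cdot|^2$, so that $D''\geq1$ along geodesics. On $B_{s+w}\setminus B_{s-3r}$ the function $D$ varies by less than $\gamma=r^{0.997}$. Prolong the flight until it enters a previously hit ball or leaves $B_{s+w}$.

Suppose first that it enters a previously hit ball $b$. The violation is then a hit, and $z$ is within $3r$ of a point $y'\in[a,b]$. By convexity, $D$ is nondecreasing from $y'$ to one of the endpoints. If that endpoint is within length $\rho_1$ of $y'$, then (i) holds. Otherwise $|D'(y')|\le\gamma/\rho_1=r^{0.447}$. At length $t$ from $y'$ we then have
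\[
\gamma\ge D-D(y')\ge t^2/2-r^{0.447}t .
\]
It follows that $|a-b|\le Cr^{0.447}$ and $|a|,|b|\ge s-3r-r^{0.894}$, so (ii) holds. In both cases $z\in\cP\cap V(S_*)\subset S_*$, a contradiction.

Suppose next that the prolongation leaves $B_{s+w}$. If $D'(y)<-\gamma/\rho_1$, the violation is a hit, and the flight began within length $\rho_1$ of $y$ at a point of larger norm. Again (i) holds, a contradiction. Otherwise, at lengths $t\in[1/2,3]$ beyond $y$,
\[
D\ge(s-r)^2-3r^{0.447}+1/8>(s+\sqrt r)^2 .
\]
By convexity the prolongation does not return to $B_{s+w}$ within this length. So the condition defining $\sigma_s$ held strictly before $y$ was reached. This proves the claim.

\emph{Step 3: repeated attempts.} Condition on the history up to $\sigma_s$, including its variables $\xi_i$, and on $\cP\cap B_{s-2}$. Suppose that $\sigma_s<\infty$ and that the particle has stayed in $B_{s+w}$. The geodesic of length $3$ ahead avoids $B_{s-1}$ and all known balls. Since $D''\ge1$, its last third lies outside $B_{s+1/(3\Lambda)}$.

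Require $s_0\in[2,3]$, and require the next $15m+1$ reference steps to stay in the half-space that is bounded at their starting point and faces away from the origin. By Sparre Andersen's theorem, a symmetric walk with continuous steps stays nonnegative for $k$ steps with probability $4^{-k}\binom{2k}{k}\geq 1/(2\sqrt k)$. So these requirements have probability at least $cm^{-1/2}$.

Except with probability $Ce^{-cm}+C\eta^{1/250}$, the walk is also generic, has total length at most $Cm$, and has eight consecutive steps well inside its middle third that are alternately within distance $1$ of $100e_3$ and $-100e_3$. Now apply \eqref{e_gall}. Given the path, the eight pairs are clear and the seven variables $\xi_j$ are at most $1/10$ with probability at least $c$, whereas regularity fails with probability $o(1)$. Hence, with conditional probability at least $cm^{-1/2}$, an $m$-run is completed inside $B_{s+C_1m}$.

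Apply this at the radii $s=2C_1mj\le R-1$, $j\ge1$, taking $C_1\ge10$. Whether a run was completed before leaving $B_{s-3}$ is determined by the conditioning at radius $s$. Therefore the measure in question is at most
\[
C\Lambda e^{-\Lambda}+C(1-cm^{-1/2})^{cR/m}\le C\exp(-cR^{1/2}).\qedhere
\]
\end{proof}

\subsection{Connections between scatterers}
Divide $\T/\eps$ into congruent cubes of side $1+o(1)$, called \emph{cells}. A center is \emph{isolated} if no other center is within $r^{0.9}$ of it.

\begin{lemma}\label{l_cells}
With probability tending to one, the following statements hold.
\begin{enumerate}
\item Every cell contains at most $Cr^{-2}$ centers and at least $cr^{-2}$ isolated centers.
\item If $a,b$ are isolated, $|a-b|\le10$, and the horizontal part of $a-b$ has length at least $1$, then at least $cr^{-2}$ centers $z$ satisfy $a\nearrow z$ and $b\nearrow z$.
\end{enumerate}
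\end{lemma}
\begin{proof}
A cube of side $r^{2/3}$ contains exactly one center, lying in its middle half, with probability at least $c$. Thus (1) fails in a given cell with probability at most $C\exp(-cr^{-2})$.

For (2), add $a,b$ to $\cP$ and condition them to be isolated. Take of order $r^{-2}$ disjoint cubes $Q$ of side $r^{2/3}$ in $B(a+100e_3,1)$. Each contains a suitable $z$ with probability at least $c$. This event depends only on the centers within $3r$ of the geodesics from $a$ or $b$ to $Q$, outside the two isolation balls.

Two such tubes from the same point can meet only if their initial directions differ by $O(r^{0.1})$. A tube from $b$ stays at distance at least $1/2$ from $a$, and so subtends a solid angle $O(r^{2/3})$ at $a$. The same holds with $a$ and $b$ exchanged. The dependency graph of the events therefore has degree $\Delta\le Cr^{0.2}r^{-2}$.

A sum of $N$ indicators with dependency degree $\Delta$ falls $t$ below its mean with probability at most $\exp(-2t^2/((\Delta+1)N))$ \cite[Theorem 2.1]{Jan04}. So (2) fails for $a,b$ with probability at most $\exp(-cr^{-0.2})$. The expected number of pairs is $O(\eps^{-3}r^{-4})$, and (A3) completes the proof.
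\end{proof}

\section{Regeneration of the mechanical trajectory}\label{s_regen}
The construction in this section is carried out for a fixed $\cP$. We write the weight of a trajectory as a product of almost local factors, and expand each factor as a sum of nonnegative local terms.

\subsection{The weight of a trajectory}
A \emph{word} is a sequence $(a_0,\dots,a_N)$ of centers with $N\ge1$ and $0<|a_{i+1}-a_i|\le\eps^{-1/2}$. Fix $q_0$ and $q_N$ on the first and last spheres. A \emph{taut path} is a minimizer of
\[
L(q)=\sum_{i=0}^{N-1}d(q_i,q_{i+1})
\]
over the points $q_i$ in the closed balls $a_i$, $0<i<N$. One always exists.

Let $u_i^-$ and $u_i^+$ be its incoming and outgoing directions at $q_i$. The path is \emph{admissible at $i$} if the adjacent flights have positive length and meet no ball other than those at their ends, and if in addition
\begin{itemize}
\item $|u_i^+-u_i^-|\ge2\vartheta$, when $0<i<N$;
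\item the adjacent flight meets the sphere transversally from outside, when $i\in\{0,N\}$.
\end{itemize}
In the first case $\nabla_iL=v_i(u_i^--u_i^+)\ne0$, where $v_i=v(\eps q_i)$. Minimality then puts $q_i$ on its sphere, with $u_i^+-u_i^-=2\cos\theta_i\,\mathbf n_i$ for the outer normal $\mathbf n_i$. This is the reflection law. By Lemma \ref{l_geo}(5), a taut path that is admissible at every index is a true orbit segment. We call such a path \emph{admissible}.

Consider an orbit segment with no long flight and with $\cos\theta_i\ge\vartheta$ for $0<i<N$. Put $D_i=2v_i\cos\theta_i/r$. Let $H$ be the Hessian of $L$ on the product of the interior spheres, and put $\hat H=D^{-1/2}HD^{-1/2}$. Both matrices are tridiagonal, with $2\times2$ blocks. Write $J_i=J(q_i,q_{i+1})$.

\begin{lemma}\label{l_hill}
Let $C_0$ be large and let $q$ be such a segment. For any points $q_i'$ in the same closed balls, with the same endpoints,
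\begin{equation}\label{e_convex}
L(q')\ge L(q)+\frac14\sum_{0<i<N}D_i|q_i'-q_i|^2 .
\end{equation}
Thus $q$ is the unique taut path with its word and endpoints. Moreover, $\hat H\ge\frac12\Id$, and on these segments
\begin{equation}\label{e_hill}
d\mu=\frac{\cos\theta_0\cos\theta_N}{\det\hat H}\prod_{i=0}^{N-1}J_i\prod_{i=1}^{N-1}\frac{r^2}{4v_i^2}\;dq_0\,dq_N .
\end{equation}
\end{lemma}
\begin{proof}
We have $\nabla_iL=-rD_i\mathbf n_i$, and $-\mathbf n_i\cdot(q_i'-q_i)\ge|q_i'-q_i|^2/(2r)$ in the ball. Lemma \ref{l_geo}(1) gives \eqref{e_convex} with coefficient $D_i/2-C\eps$. This is at least $D_i/4$, because $D_i\ge cC_0\eps$. Likewise $H$ is $D$ plus the restriction of the ambient Hessian of $L$, which is at least $-C\eps$. Hence $\hat H\ge\frac12\Id$.

Let $B_i$ be the restriction of $\partial_x\partial_yd(q_i,q_{i+1})$ to the two tangent planes. By Lemma \ref{l_geo}(3), $|\det B_i|=J_i\cos\theta_i\cos\theta_{i+1}$. The flux is area times Lebesgue measure on the tangential momentum, and the momentum is $-\nabla_xd$. So $d\mu=|\det B_0|\,dq_0\,dq_1$.

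Differentiating the reflection equations with $q_0$ fixed gives $\partial q_1/\partial q_N=-(H^{-1})_{1,N-1}B_{N-1}$. The minor complementary to this corner block is block triangular. Jacobi's identity therefore gives
\[
|\det(H^{-1})_{1,N-1}|=\frac1{\det H}\prod_{i=1}^{N-2}|\det B_i| .
\]
The change of variables from $q_1$ to $q_N$ is injective by \eqref{e_convex}. Since $\det H=\det\hat H\prod D_i^2$, we obtain \eqref{e_hill}.
\end{proof}

A collision is a \emph{break} if its coin succeeds or if $\cos\theta_i<\vartheta$. The breaks divide the stationary orbit into \emph{pieces}. A piece is \emph{lost} if it contains a long flight. By Lemma \ref{l_reg} and the geometric tail of the gaps between coins, the $\aP$-measure that flight $0$ belongs to a lost piece is negligible. Define
\[
\sQ(\cdot)=\eps^{-2}\,\sP(\text{a piece that is not lost starts at }0\text{ and belongs to }\cdot\,).
\]
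The condition $\cos\theta_i<\vartheta$ has probability $C_0^2\eps^2r^2=o(\eps^2)$. Hence, in mean over $\cP$,
\begin{equation}\label{e_tv}
\|\sQ-\sP(\text{the first $N$ flights}\in\cdot\,)\|_{\rm TV}\to0,
\end{equation}
where $N\ge1$ is geometric with parameter $\eps^2$ and independent of the orbit.

For any taut path, set $\varphi_i=0$ if it is not admissible at $i$. Otherwise put
\begin{align*}
\varphi_i&=(1-\eps^2)\frac{r^2}{4v_i^2}\sqrt{J_{i-1}J_i}\;e^{-\tr(\log\hat H)_{ii}},\qquad 0<i<N,\\
\varphi_0&=p(\theta_0)\cos\theta_0\sqrt{J_0},\qquad
\varphi_N=p(\theta_N)\cos\theta_N\sqrt{J_{N-1}}.
\end{align*}
Here $p(\theta)$ is $1$ if $\cos\theta<\vartheta$, and is $\eps^2$ otherwise. If the path is inadmissible at some other index, we replace the exponential by $4$, which is an upper bound for it on admissible paths. Since $\log\det=\tr\log$, the density of $\sQ$ in the word and its endpoints is
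\begin{equation}\label{e_product}
(\eps^2Z)^{-1}\prod_{i=0}^N\varphi_i .
\end{equation}

\subsection{Local lower bounds}
Flight $j$ is \emph{good} if $(a_{j-1},a_j,a_{j+1},a_{j+2})$ is a word, and the broken geodesic through these centers has its three lengths and its two turning angles at least $r^{1/10}$. This is a property of the labels. If collisions $j$ and $j+1$ are $1$-regular and no adjacent flight is long, then flight $j$ is good. On a good flight of an admissible path,
\begin{equation}\label{e_good}
D_j,D_{j+1}\ge cr^{-9/10},\qquad\|\hat H_{j,j+1}\|\le Cr^{4/5}.
\end{equation}

For $k\ge1$ we define an interval $W_k(i)\subset[0,N]$, the \emph{window of level $k$}. Its right end is the least $t$ for which $2k$ good flights $j$ satisfy $[j-1,j+2]\subset[i,t]$. If there is no such $t$, the right end is $N$, and the window is \emph{anchored} there. The left end is defined symmetrically. The \emph{data} of the window are its labels, the place of $i$ among them, which ends are anchored, and the points $q_0$ or $q_N$ at the anchored ends.

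Let $\psi_{i,k}$ be the infimum of the factor $\varphi$ at the distinguished index, over all taut paths of any length with the same window data. It is nondecreasing in $k$. On admissible paths it equals $\varphi_i$ for large $k$, by uniqueness.

We also put $\psi_{i,-1}=0$, $W_0(i)=[i-1,i+1]$, and
\[
\psi_{i,0}=\frac r{3|a_i-a_{i-1}|}\cdot\frac r{3|a_i-a_{i+1}|}\quad\text{at a valley or a peak}.
\]
Elsewhere, including the two ends, $\psi_{i,0}=0$. Every taut path is admissible at a valley or a peak, since both pairs are clear and the path nearly reverses direction. If the whole path is admissible, then at this index $\tr(\log\hat H)_{ii}\le\tr(\hat H-\Id)_{ii}\le Cr$. Hence at a valley or a peak of any taut path
\begin{equation}\label{e_level0}
1/10\le\psi_{i,0}/\varphi_i\le4/9+o(1).
\end{equation}
In particular $\psi_{i,0}\le\psi_{i,1}$. If the path is admissible and both adjacent flights are good, the ratio is $4/9+o(1)$. Indeed, row $i$ of $\hat H-\Id$ is then $O(r^{4/5})$, and $|\log x|\le2|x-1|$ for $x\ge1/2$.

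\begin{lemma}\label{l_locality}
Let $k\geq 1$. If all collisions in the window $W_k(i)$ of a piece that is not lost are $k$-regular, then $\psi_{i,k}\ge(1-\delta_k)\varphi_i$.
\end{lemma}
\begin{proof}
Write $\delta=\delta_k$. Let $q'$ be any taut path with the same window data. Align the indices and put $\Delta_j=q_j'-q_j$. If both ends are anchored, then $q'=q$, so assume otherwise.

\emph{Positions.} For $1\le l\le2k$, let $[s_l,t_l]$ be the interval whose first and last flights are the $l$th good flights counted on either side of $i$. At an anchored end, use that end of the piece for every $l$. There $\Delta=0$. Put
\[
e_l=\sum_{s_l<j<t_l}D_j|\Delta_j|^2 .
\]
Exchange the interior points of $q$ and $q'$ on $[s_l,t_l]$. By \eqref{e_convex} and the minimality of $q'$, the sum of the two lengths increases by at least $e_l/4$. All terms cancel except those of the first and last flights. Lemma \ref{l_geo}(2) bounds what remains, giving
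\[
e_l\le Cr^{-1/10}\big(|\Delta_{s_l}||\Delta_{s_l+1}|+|\Delta_{t_l-1}||\Delta_{t_l}|\big).
\]
Since $|\Delta_j|\le2r$, we get $e_{2k}\le Cr^{1.9}$. By \eqref{e_good}, we also get $e_l\le r^{2/3}e_{l+1}$ for $l<2k$. Regularity gives $D_j\ge c\delta/r$, so
\begin{equation}\label{e_close}
|\Delta_j|\le r^{1+k/3}\delta^{-1/2}\le r\delta^{30}\qquad(s_k\le j\le t_k).
\end{equation}
These indices include $i$ and its neighbors. By regularity and Lemma \ref{l_geo}, $q'$ is admissible at $i$. It has the same value of $p$ if $i$ is an end, and the explicit factors in $\varphi_i$ change by a relative amount $O(\delta^{20})$. This finishes the proof if $i$ is an end, or if $q'$ is not admissible.

\emph{Determinants.} In the remaining case let $I=\{j:s_k<j<t_k\}$. Take a unit vector $e$ supported at $i$, and put $x=(\hat H+\lambda)^{-1}e$ for $\lambda\ge0$. For a good flight $j\ge i$, the equations with index greater than $j$ give
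\[
\|x_{>j}\|\le2\|\hat H_{j+1,j}\|\,|x_j|\le r^{2/3}|x_j| .
\]
The same holds on the left. Iterating, we find $\|x_{I^c}\|\le Cr^{2k/3}/(1+\lambda)$. With $\hat H_I$ the principal submatrix, it follows that
\[
\|x_I-(\hat H_I+\lambda)^{-1}e\|\le Cr^{2k/3}/(1+\lambda)^2 .
\]
The formula $\log A=\int_0^\infty((1+\lambda)^{-1}-(A+\lambda)^{-1})\,d\lambda$ shows that $(\log\hat H)_{ii}$ and $(\log\hat H_I)_{ii}$ differ by $O(r^{2k/3})$. The same is true for the matrix $\hat H'$ of $q'$.

Identify corresponding tangent planes by rotations through angles $O(\delta^{30})$. On $I$, the second and third derivatives of $d$ are $O(\delta^{-1})$ and $O(\delta^{-2})$. Also $D_j^{-1}\le C/\delta$, and the relative change of $D_j$ is $O(\delta^{28})$. So every block of $\hat H_I-\hat H_I'$ is $O(\delta^{20})$. The matrix is tridiagonal, so the same bound holds for its norm, whatever the size of $I$. The integral formula gives $\|\log\hat H_I-\log\hat H_I'\|\le C\delta^{20}$. Thus $\varphi_i(q')\ge(1-C\delta^{20})\varphi_i(q)$.
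\end{proof}

\subsection{Cuts}
In a piece that is not lost, define the \emph{level} of collision $i$ by
\[
k_i=\min\{k\ge0:\xi_i\varphi_i\le\psi_{i,k}\}.
\]
We call $W_{k_i}(i)$ the window of $i$. By Lemma \ref{l_locality},
\begin{equation}\label{e_culprit}
k_i>k\ge1\quad\Longrightarrow\quad W_k(i)\text{ contains a collision that is not $k$-regular.}
\end{equation}
A \emph{cut} is a valley of level $0$ that is not in the interior of the window of any other collision. The cuts divide the piece into \emph{segments}: a head, a sequence of \emph{blocks}, and a tail. A piece with no cut is a single segment.

\begin{proposition}\label{p_markov}
There are nonnegative functions $\alpha,h$ on $\cP$, and a symmetric nonnegative kernel $T$, with $h=\alpha+Th$ and the following properties under $\sQ$.
\begin{enumerate}
\item The expected number of cuts at $a$ is $h(a)^2$. The expected number of blocks from $a$ to $b$ is $K(a,b)=h(a)T(a,b)h(b)$. The first cut and the last cut each have law $\kappa=\alpha h$.
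\item Suppose that the $j$th cut is at $a$. Given the labels and levels up to that cut, the next cut is at $b$ with probability $K(a,b)/h(a)^2$. There is no further cut with probability $\kappa(a)/h(a)^2$.
\item On the event of Lemma \ref{l_cells}, $T(a,b)\ge cr^2$ for the pairs in part \textup{(2)} of that lemma.
\end{enumerate}
\end{proposition}
\begin{proof}
Given the piece, the levels are independent. By \eqref{e_product}, the word, endpoints and levels have joint density
\begin{equation}\label{e_marked}
(\eps^2Z)^{-1}\prod_{i=0}^N(\psi_{i,k_i}-\psi_{i,k_i-1}).
\end{equation}
This holds for \emph{all} words, endpoints and levels, with no constraint of admissibility. Indeed, if the data do not come from an orbit, then a taut path is inadmissible at some $i$, and every $\psi_{i,k}$ vanishes.

At a cut, $\psi_{i,0}$ is the product of a factor for the incoming pair and a factor for the outgoing pair, each including the indicator of its relation $\nearrow$. Assign these factors to the two adjacent segments. Every other factor in \eqref{e_marked} depends only on the segment containing its index. Whether a window fits inside a segment, and whether that segment has an interior cut, can also be read from the segment alone. Consequently any head, blocks and tail with matching end labels can be concatenated, and their weights multiply.

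Let $T(a,b)$ be the total weight of the blocks from $a$ to $b$. Let $\alpha(a)$ be $(\eps^2Z)^{-1/2}$ times the total weight of the heads ending at $a$, integrated over $q_0$. All our definitions are invariant under reversal of the path. So $T$ is symmetric, and $\alpha$ is also the weight of the tails. The sequence of cuts equals $(b_1,\dots,b_l)$ with measure
\[
\alpha(b_1)T(b_1,b_2)\cdots T(b_{l-1},b_l)\alpha(b_l).
\]
Statements (1) and (2) follow with $h=\sum_{l\ge0}T^l\alpha$, which is finite because $\sQ[N]<\infty$. For (3), the word $(a,z,b)$ with level $0$ at the peak $z$ is a block of weight at least $cr^4$, and there are at least $cr^{-2}$ choices of $z$.
\end{proof}

We now show that cuts are frequent. For $k\ge1$, let $\cZ_k$ be the event that flight $0$ is good and, for some $l\ge k$, is separated by at most $12l$ good flights from a collision that is not $l$-regular. This event does not involve the coins.

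\begin{lemma}\label{l_cuts}
\leavevmode
\begin{enumerate}
\item $\aP(\cZ_k)\le Cr^{k/200}$. If flight $0$ is good and lies in the window of a collision of level greater than $k$, then $\cZ_k$ occurs.
\item The events that $0$ is a cut and that there is a pattern at $0$ differ by a set of $\aP$-measure $o(1)$.
\item $\lim_{M\to\infty}\limsup_n\E\sQ(\text{no cut among the first $M$ collisions})=0$. The same holds for the last $M$ collisions.
\item For $R\le\Lambda$, $\aP(\text{a segment of diameter at least $R$ starts at }0)\le Ce^{-cR^{1/3}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A collision that is not $l$-regular accounts for at most $Cl$ good flights. By stationarity and Lemma \ref{l_reg}, $\aP(\cZ_k)\le\sum_{l\ge k}Cl\delta_l$. A window of level $l+1$ contains at most $4l+8\le12l$ good flights, so the second statement follows from \eqref{e_culprit}.

(2) Outside a set of measure $o(1)$, the piece is not lost, $\cZ_1$ fails, and collisions $-9,\dots,9$ are $1$-regular and are not breaks. Then no collision of level at least $2$ has $0$ in the interior of its window. Also, $0$ is interior to $W_1(i)$ exactly when $|i|\le3$. So $0$ is a cut exactly when it is a valley and $k_i=0$ for $|i|\le3$. At these indices, level $0$ means being a valley or a peak with $\xi_i\le4/9+o(1)$.

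(3) By Lemma \ref{l_local}, there is a pattern at some index in $[10,M)$ with probability close to one when $M$ is large. By \eqref{e_tv}, the exceptional events in the proof of (2) have measure $o(1)$ under $\E\sQ$ at each of these indices. So the pattern is a cut. Time reversal gives the last statement.

(4) Let $R$ be large and $m=\lceil(R/3)^{1/3}\rceil$. We claim that a segment whose collisions are all $m$-regular contains no $m$-run. Its windows of positive level lie inside it, so \eqref{e_culprit} bounds all its levels by $m$. Suppose that it contains a run. The collisions of the run at distance at least $4$ from its ends have level at most $1$. The seven collisions of the pattern have level $0$, by \eqref{e_level0}. Any other collision is separated from the center of the pattern by more than $2m+2$ flights of the run, so its window does not cover that center. The center is then a cut inside the segment, which is impossible.

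Thus a segment of diameter at least $R$ either contains a collision that is not $m$-regular, or leaves the ball of radius $R/3$ about its first scatterer before completing a run. Each collision belongs to at most two segments. So the first case has measure at most $C\delta_m$, by stationarity. Lemma \ref{l_run} bounds the second.
\end{proof}

\section{The Dirichlet form of the cuts}\label{s_form}
For functions $\zeta,\zeta'$ on $\cP$, put
\[
\cE(\zeta,\zeta')=\frac12\sum_{a,b}K(a,b)(\zeta(b)-\zeta(a))(\zeta'(b)-\zeta'(a)),\qquad \cE(\zeta)=\cE(\zeta,\zeta).
\]
A function $f$ on $\T$ is identified with $a\mapsto f(\eps a)$. Let $\bar\zeta$ be the step function whose value on each cell is the mean of $\zeta$ over the isolated centers there. We also regard $\bar\zeta$ as a function on $\T$.

For a cell $A$, let $\operatorname{osc}_A\zeta$ be the root mean square of $\zeta(a)-\zeta(a')$ over isolated $a\in A$ and $a'\in A'$, maximized over the cells $A'$ equal or adjacent to $A$.

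\begin{lemma}\label{l_poincare}
With probability tending to one, every $\zeta$ satisfies
\[
\eps^3\sum_A(\eps^{-1}\operatorname{osc}_A\zeta)^{3/2}\le C\,\cE(\zeta)^{3/4}.
\]
\end{lemma}
\begin{proof}
Work on the event of Lemma \ref{l_cells}. Put $\hat h=h/(r\sqrt\eps)$. Since
\[
h(a)^2=\eps^{-2}\,\sP(0\text{ is a cut},\ a_0=a),
\]
we have $\hat h\le C$. Let $\hat h_A$ be its minimum over the isolated centers of $A$.

Let $A''$ be the translate of $A$ by five cells in direction $e_1$, and let $A'$ be equal or adjacent to $A$. Then $T\ge cr^2$ between the isolated centers of $A'$ and those of $A''$. Since $h\ge Th$, both $\hat h_{A''}$ and $\hat h_{A'}$ are at least $c$ times the mean of $\hat h$ over the isolated centers of $A$. Comparing values of $\zeta$ through $A''$, we obtain
\[
\eps^3\sum_A\hat h_A^2(\eps^{-1}\operatorname{osc}_A\zeta)^2\le C\cE(\zeta).
\]
By H\"older's inequality, it remains to show that $\eps^3\sum_A\hat h_A^{-6}\le C$ with probability tending to one.

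Fix $A$ and $k\ge1$, and put $N=4k+4$. Consider the words $(a_{-N/2},\dots,a_{N/2})$ in which $a_{2j}$ is an isolated center of the cell $A$ translated by $5j$ cells in direction $e_1$, and every odd index is a peak. By Lemma \ref{l_cells}, there are at least $c^kr^{-2(N+1)}$ such words. When the endpoints lie in fixed caps about the tops of their spheres, the taut path is admissible. By \eqref{e_hill} and \eqref{e_level0}, each word has flux at least $c^kr^{2(N+1)}$.

Require also that the interior coins fail and that the interior variables $\xi_i$ are at most $1/10$. This gives an event of $\sP$-measure at least $c_1^k\eps^3$, for a constant $c_1\in(0,1)$. On this event, if the piece is not lost, the interior collisions have level $0$ and the interior flights are good. Windows of level at most $k$ from the other collisions do not have $0$ in their interior. So $0$ is a cut unless $\cZ_k$ occurs or the piece is lost.

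Call $A$ \emph{$k$-poor} if these two exceptions, intersected with $\{a_0\in A\}$, have $\sP$-measure greater than $c_1^k\eps^3/2$. If $A$ is not $k$-poor, the mean of $\hat h^2$ over its isolated centers is at least $cc_1^k$. Since $\hat h\le C$, it follows that $\hat h_A\ge cc_1^k$. By Markov's inequality, the fraction $\beta_k$ of $k$-poor cells satisfies
\[
\E\beta_k\le Cc_1^{-k}(r^{k/200}+\eps^{100}).
\]
Let $k_*$ be the least $k$ with $r^{k/400}\le\eps^{10}$. Then $c_1^{-k_*}=\eps^{-o(1)}$, and with probability tending to one no cell is $k_*$-poor. In that case
\[
\eps^3\sum_A\hat h_A^{-6}\le C+C\sum_{k<k_*}c_1^{-6k}\beta_k .
\]
The expectation of the last sum tends to zero.
\end{proof}

\begin{proposition}\label{p_form}
Let $f\in C^\infty(\T)$ and $C_2<\infty$. Then $\cE(f)$ is bounded in probability, and
\[
\sup\big\{|\cE(\zeta,f)+\kappa(\zeta\,Gf)|:\ |\zeta|\le C_2,\ \cE(\zeta)\le C_2\big\}\to0\quad\text{in probability}.
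\]
\end{proposition}
\begin{proof}
In this proof the constants may depend on $f$ and $C_2$. We work on the events of Lemmas \ref{l_cells} and \ref{l_poincare}. All error bounds are uniform in $\zeta$.

\emph{Step 1: the limiting blocks.} Consider the two-sided marked walk of Lemma \ref{l_local}, with rate $g(x)$. Let $\nu_x(dz)$ be the probability that there is a pattern at $0$ and that the displacement to the next pattern lies in $dz$. Define $\nu_x^M$ by requiring in addition that the next pattern occurs within $M$ steps and that $|z|\le M$. Both measures are symmetric, by time reversal. The measure $\nu_x^M$ has a density bounded uniformly in $x$, because the first step lies in $B(100e_3,20)$.

A pattern at $i$ prescribes the types of four flights and three variables $\xi_j$ on each side of $i$, as well as the type of $\xi_i$. A pattern at an index on one side of $i$ involves nothing further on the other side. So the stretches between successive patterns are independent and identically distributed, with exponential tails. Their displacements have mean zero. Comparing the central limit theorem for these stretches with the one for the steps, we find
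\begin{equation}\label{e_cov}
\int z\otimes z\,\nu_x(dz)=\frac2{3g(x)^2}\Id .
\end{equation}

\emph{Step 2: truncation.} Let $K^M$ count only the blocks with at most $M$ flights, displacement at most $M$, and isolated ends. This kernel is symmetric. Let $\cE^M$ be its form. By Lemma \ref{l_cuts}(4), the squared displacement of a block starting at $0$ is uniformly integrable under $\aP$. Here displacements exceeding $\Lambda$ contribute negligibly, since the torus has diameter $C/\eps$. In particular $\E\cE(f)\le C$.

A center fails to be isolated with probability $O(r^{0.7})$. Lemmas \ref{l_local} and \ref{l_cuts}(2) therefore give
\[
\lim_{M\to\infty}\limsup_n\E(\cE-\cE^M)(f)=0.
\]
By Cauchy--Schwarz, we may replace $\cE(\zeta,f)$ by $\cE^M(\zeta,f)$, provided that we let $M\to\infty$ last.

\emph{Step 3: averaging at one scatterer.} Put
\[
m_a=\frac{4\pi^2r^2v(\eps a)^2}{\eps^2Z}\asymp\eps r^2,\qquad \hat\nu_a=\frac1{m_a}\sum_bK^M(a,b)\,\delta_{b-a},
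\]
where $\delta_z$ is a point mass. The mass of $\hat\nu_a$ is at most $1+o(1)$. By Lemma \ref{l_cuts}(2), replacing cuts by patterns changes $\hat\nu_a$ by $o(1)$ in mean, averaged over $a$. So does dropping the requirement of isolation.

After these changes, Lemma \ref{l_local} identifies the first two moments of the integral of any bounded continuous function against $\hat\nu_a$, and shows that its variance tends to zero. Hence $\hat\nu_a-\nu^M_{\eps a}\to0$ weakly, in probability for a typical $a$. The limit has a bounded density, so the convergence is uniform over indicators of cubes.

In particular $\int z\,\hat\nu_a(dz)$ is bounded and tends to zero for a typical $a$. By the symmetry of $K^M$,
\[
\cE^M(\zeta-\bar\zeta,f)=-\sum_{a\text{ isolated}}\eps^2m_a\,\frac{\zeta(a)-\bar\zeta(a)}\eps\Big(\nabla f(\eps a)\cdot\!\int z\,\hat\nu_a(dz)+O(\eps M^2)\Big).
\]
This tends to zero by Lemma \ref{l_poincare} and H\"older's inequality with exponents $3/2$ and $3$.

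\emph{Step 4: averaging over cells.} We have
\[
\cE^M(\bar\zeta,f)=\frac{\eps^3}2\sum_{A,B}\frac{\bar\zeta(B)-\bar\zeta(A)}\eps\,Y_{AB},\qquad
Y_{AB}=\eps^{-2}\!\!\sum_{a\in A,\,b\in B}\!\!K^M(a,b)(f(\eps b)-f(\eps a)).
\]
For fixed $M$, the variables $Y_{AB}$ are bounded, and they vanish unless $A$ and $B$ are within distance $M$. By Step 3 and the law of large numbers for the Poisson points in a cell,
\[
Y_{AB}-\int_A\varpi(\eps y)\int\mathbf 1_B(y+z)\,z\cdot\nabla f(\eps y)\,\nu^M_{\eps y}(dz)\,dy\to0
\]
in probability for a typical $A$. Another application of H\"older's inequality gives
\begin{equation}\label{e_cont}
\cE^M(\bar\zeta,f)=\frac12\iint\frac{\bar\zeta(x+\eps z)-\bar\zeta(x)}\eps\,z\cdot\nabla f(x)\,\nu_x^M(dz)\,\varpi(x)\,dx+o(1).
\end{equation}
Lemma \ref{l_poincare} also gives, for every $z$,
\begin{equation}\label{e_shift}
\|\bar\zeta(\cdot+\eps z)-\bar\zeta\|_{L^{3/2}(\T)}\le C\eps(1+|z|).
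\end{equation}

By the Riesz--Kolmogorov criterion, a bounded sequence of step functions satisfying \eqref{e_shift} has a subsequence that converges in $L^{3/2}$. Its limit $\zeta_\infty$ satisfies $\|\nabla\zeta_\infty\|_{3/2}\le C$, and the difference quotients converge weakly to $z\cdot\nabla\zeta_\infty$. By \eqref{e_cov}, the limit of the integral term in \eqref{e_cont} differs from
\[
\int\frac{\nabla\zeta_\infty\cdot\nabla f}{3g^2}\,\varpi=-\int\zeta_\infty\,Gf\,\varpi
\]
by an amount that tends to zero with $1/M$, uniformly in the sequence. Consequently $\cE(\zeta,f)+\int\bar\zeta\,Gf\,\varpi\to0$ in probability, uniformly in $\zeta$.

\emph{Step 5: the first cut.} By Lemma \ref{l_cuts}(3),(4) and \eqref{e_tv}, the macroscopic law $\kappa$ of the first cut converges weakly to $\varpi\,dx$. By stationarity, the $\sP$-measure of hitting $a$ in the first $M$ collisions is at most $CM\eps^3r^2$. So, apart from a remainder whose mass is small when $M$ is large, $\kappa$ is carried by isolated centers and gives each a mass at most $CM\eps^3r^2$.

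Against this part of $\kappa$, Lemma \ref{l_poincare} allows us to replace $\zeta$ by $\bar\zeta$. Then \eqref{e_shift} allows us to replace $\bar\zeta$ by its mollification at a small fixed scale. The mollified functions are equicontinuous. Hence $\kappa(\zeta\,Gf)-\int\bar\zeta\,Gf\,\varpi\to0$, uniformly in $\zeta$. Together with Step 4, this proves the proposition.
\end{proof}

\section{Convergence of the collision process}\label{s_skeleton}
Write $x_k=\eps a_k$.

\begin{proposition}\label{p_skeleton}
Let $\Gamma_0$ be a uniformly bounded probability density with respect to $\sP$ that depends only on $\cP$, $a_0$ and $a_1$. Suppose that the law of $x_0$ under $\Gamma_0\sP$ converges in probability to a deterministic law. Then, under $\Gamma_0\sP$, the process $(x_{\lfloor t/\eps^2\rfloor})_{t\ge0}$ converges in the quenched sense to the diffusion on $\T$ with generator $G$ and that initial law.
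\end{proposition}
\begin{proof}
Fix $f\in C^\infty(\T)$ and put $F=f-Gf$. Let $\hat f(a)$ be the expected value of $F$ at the last cut, for the chain of Proposition \ref{p_markov} started at $a$. Where $h=0$, put $\hat f=f$. The Markov property gives
\[
\cE(\hat f,\zeta)+\kappa(\hat f\zeta)=\kappa(F\zeta)\qquad\text{for all }\zeta.
\]
The function $\hat f$ is bounded. Taking $\zeta=\hat f$ shows that its energy is bounded in probability. Now take $\zeta=\hat f-f$. By Proposition \ref{p_form},
\begin{equation}\label{e_energy}
\cE(\zeta)+\kappa(\zeta^2)=-\cE(\zeta,f)-\kappa(\zeta\,Gf)\to0 .
\end{equation}

This makes $\zeta$ small at all cuts simultaneously. To see this, let $S=\{|\zeta|\ge\lambda\}$, and let $e(a)$ be the probability that the chain started at $a$ visits $S$. Then
\[
\sQ(\text{some cut is in }S)=\kappa(e)=\cE(e)+\kappa(e^2)\le\lambda^{-2}\big(\cE(\zeta)+\kappa(\zeta^2)\big).
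\]
The second equality holds because $e$ is harmonic off $S$ for the killed chain and equals $1$ on $S$. The inequality is the Dirichlet principle, with competitor $\min(|\zeta|/\lambda,1)$.

Let $\tau$ be a bounded stopping time for the labels $(a_k)_{k\ge0}$, and let $\Gamma$ be a function of the labels up to $\tau$ with $|\Gamma|\le1$. Let $\sigma$ be the index of the first cut at or after $\tau$. The event that $\sigma$ is the $j$th cut, and the value of $\Gamma$ on that event, are determined by the labels and levels up to the $j$th cut. By Proposition \ref{p_markov}(2),
\[
\sQ\big[\Gamma\,(F(\text{last cut})-\hat f(a_\sigma));\ \sigma\text{ exists}\big]=0 .
\]

If $\tau<N$ and $\sigma$ does not exist, then either $N\le\tau+M$, or there is no cut among the last $M$ collisions. By \eqref{e_tv} and Lemma \ref{l_cuts}(3), this event has measure $o(1)$. By Lemma \ref{l_cuts}(4), all segments have macroscopic diameter at most $\eps\Lambda=o(1)$, outside a negligible event. Combining these facts with \eqref{e_energy}, we obtain
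\[
\sP\big[\Gamma\,(F(x_N)-f(x_\tau));\ \tau<N\big]=o(1).
\]
Here $N$ is the independent geometric time of \eqref{e_tv}. The error tends to zero in probability, uniformly in $\tau$ and $\Gamma$.

Subtract the same identity for a stopping time $\tau'\ge\tau$, and integrate out $N$. With $\beta=1-\eps^2$, this gives
\begin{equation}\label{e_mart}
\sP\Big[\Gamma\Big(\beta^{\tau'}f(x_{\tau'})-\beta^\tau f(x_\tau)+\eps^2\sum_{\tau<k\le\tau'}\beta^{k-1}(f-Gf)(x_k)\Big)\Big]=o(1).
\end{equation}
For $\tau\ge1$ we may include $\Gamma_0$ in $\Gamma$, so \eqref{e_mart} holds under $\Gamma_0\sP$ as well. The first step is macroscopically small and can be ignored. From any subsequence, choose a further one along which the errors tend to zero almost surely for all trigonometric polynomials $f$. Fix the environments.

Let $\tau'\le t_0/\eps^2$ and $\tau'-\tau\le\lambda/\eps^2$. Absorbing $\beta^{-\tau}$ into $\Gamma$, we see from \eqref{e_mart} that the mean of $\Gamma(f(x_{\tau'})-f(x_\tau))$ is $O(\lambda)+o(1)$. Apply this to $f^2$ with $\Gamma=1$, and to $f$ with $\Gamma$ a multiple of $f(x_\tau)$. The mean of $(f(x_{\tau'})-f(x_\tau))^2$ is then $O(\lambda)+o(1)$. Aldous' criterion \cite{Ald78} gives tightness in the Skorokhod space.

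By \eqref{e_mart}, every limit $\cX$ makes
\[
e^{-t}f(\cX_t)+\int_0^te^{-s}(f-Gf)(\cX_s)\,ds
\]
a martingale. Integration by parts turns this into the martingale problem for $G$. That problem is well posed, since $G$ is smooth and elliptic on $\T$ \cite[Chapter 8]{EK86}. The limit has continuous paths, so the convergence is locally uniform.
\end{proof}

\section{The process in physical time}\label{s_time}
\begin{proof}[Proof of Theorem \ref{t_skeleton} and Theorem \ref{t_main}\textup{(1)}]
We first pass from $\sP$ to the given initial law. By approximation in $L^1$, we may take $p_0$ continuous. The scatterers cover a set of initial probability $o(1)$, so the conditioning has no effect in the limit.

Let $t_i$ be the duration of flight $i$. On the orbits that have collisions, the Liouville measure $v\,dy\,du$ of the energy surface equals $d\mu\,dt$. Before conditioning, the last collision before time $0$ therefore has $\sP$-density
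\[
\eps^3Z\int_0^{t_0}\frac{p_0(\eps y(t),u(t))}{v(\eps y(t))}\,dt ,
\]
where $(y(t),u(t))$ runs along flight $0$. Restrict this density to flights that are not long. By Lemma \ref{l_reg}, it then differs by $o(1)$ in $L^1(\aP)$ from
\[
\eps^3Z\,\frac{|a_1-a_0|}{v(x_0)^2}\,p_0\Big(x_0,\frac{a_1-a_0}{|a_1-a_0|}\Big).
\]
This function is uniformly integrable. By Lemma \ref{l_local}, its $\aP$-integral tends to $\iint p_0=1$. Hence long initial flights and collisionless orbits have vanishing probability.

Truncate the function at a large constant and normalize it. By Lemma \ref{l_local}, as in Step 3 of Proposition \ref{p_form}, the resulting law of $x_0$ converges in probability. So Proposition \ref{p_skeleton} applies. Removing the truncation gives convergence of the collision positions under the actual initial law. Uniform integrability also shows that events of vanishing $\aP$-measure have vanishing probability under that law.

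We turn to the clock. Fix $t_*<\infty$. With probability tending to one, none of the first $t_*/\eps^2$ flights is long. Put
\[
\chi_i=t_i\mathbf 1_{\{\text{flight $i$ is not long}\}}-\frac1{g(x_i)v(x_i)} .
\]
This sequence is stationary under $\aP$ and has uniformly exponential tails. Group its terms into consecutive strings of length $M$. By Lemma \ref{l_local},
\[
\limsup_n\aP\Big[\max_{k\le t_*/\eps^2}\eps^2\Big|\sum_{i<k}\chi_i\Big|\Big]
\le t_*\limsup_n\aP\Big[\Big|\frac1M\sum_{i<M}\chi_i\Big|\Big]\le\frac{Ct_*}{\sqrt M}.
\]
Letting $M\to\infty$, we see that the clock converges, jointly with the positions, to $\int_0^tds/(gv)(\cX_s)$.

This limit is continuous, strictly increasing and unbounded, so the inverse clocks converge too. During a flight that is not long, $X^n$ moves by $O(\sqrt\eps)$. Hence $X^n$ converges on $\T$ to the time change of $\cX$ with generator $gvG=\mathscr G$.

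Finally, an elliptic diffusion that reaches the smooth boundary of $O$ leaves $\overline O$ immediately. So stopping at the exit from $O$ is almost surely continuous at the limiting path. The original dynamics agrees with the dynamics on $\T$ in a neighborhood of $\overline O$, and both statements follow.
\end{proof}

\section{The boundary of $\Omega$}\label{s_boundary}
\begin{proof}[Proof of Theorem \ref{t_main}\textup{(2)} and \textup{(3)}]
For (2), approximate $p_0$ in $L^1$ by its normalized restrictions to compact sets. On a bounded time interval, $\mathscr X$ stays in a compact subset of $\Omega$ with probability as close to one as we wish. Apply part (1) with a set $O$ containing this compact set. Then $X^n$ stays in $O$ with nearly the same probability, and the stopping has no effect.

For (3), the diffusion $\mathscr X$ is symmetric with respect to $v\,dx$. Its Dirichlet form is the closure of
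\[
\int_\Omega\frac{v^2}{3g}|\nabla f|^2,\qquad f\in C_c^\infty(\Omega).
\]
Such a form is recurrent, and hence conservative, if its domain contains functions that tend to $1$ almost everywhere and whose energies tend to zero \cite[Theorem 1.6.3]{FOT11}.

Put $V=E-\cU$, so that $v^2=2V$ and $V=0$ on $\partial\Omega$. By Sard's theorem and the divergence theorem, for almost every $s>0$,
\[
\int_{\Omega\cap\{V=s\}}|\nabla V|=-\int_{\Omega\cap\{V>s\}}\Delta V\le C .
\]
Let $f_\lambda$ be $0$ on $\{V\le\lambda^2\}$, be $1$ on $\{V\ge\lambda\}$, and be linear in $\log V$ in between. It is Lipschitz and has compact support in $\Omega$. By the coarea formula, its energy is at most
\[
\frac C{\log^2\lambda}\int_{\lambda^2}^\lambda\frac{ds}s=\frac C{|\log\lambda|}.
\]
Letting $\lambda\to0$ shows that the lifetime is infinite from almost every starting point. This suffices, because the initial law has a density.
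\end{proof}

\begin{remark}
Part (2) also covers $\cU=|x|$ with $E>0$ and $\cU=-1/|x|$ with $E<0$, the two potentials singled out in \cite{HRW15}. Take $g$ constant and $\Omega=\{\cU<E\}\setminus\{0\}$. The cutoff above handles the outer sphere. Near the origin $v^2\le C/|x|$, so a cutoff that is linear in $\log|x|$ has vanishing energy as well.
\end{remark}

\begin{thebibliography}{BNPP15}
\bibitem[Ald78]{Ald78} D. Aldous, \emph{Stopping times and tightness}, Ann. Probab. \textbf{6} (1978).
\bibitem[BBS83]{BBS83} C. Boldrighini, L. A. Bunimovich and Ya. G. Sinai, \emph{On the Boltzmann equation for the Lorentz gas}, J. Stat. Phys. \textbf{32} (1983).
\bibitem[Ber87]{Ber87} H. Berbee, \emph{Chains with infinite connections: uniqueness and Markov representation}, Probab. Theory Related Fields \textbf{76} (1987).
\bibitem[BNPP15]{BNPP15} G. Basile, A. Nota, F. Pezzotti and M. Pulvirenti, \emph{Derivation of the Fick's law for the Lorentz model in a low density regime}, Comm. Math. Phys. \textbf{336} (2015).
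\bibitem[BR13]{BR13} K. Burdzy and D. Rizzolo, \emph{A random flight process associated to a Lorentz gas with variable density in a gravitational field}, arXiv:1310.7312.
\bibitem[BT10]{BT10} S. Bolotin and D. Treschev, \emph{Hill's formula}, arXiv:1006.1532.
\bibitem[BT16]{BT15} S. Bolotin and D. Treschev, \emph{Anti-integrable limit}, arXiv:1601.06093.
\bibitem[CCL26]{CCL26} G. Canestrari, S. Chen and C. Liverani, \emph{Sinai billiards and the Lorentz gas in dimension three}, arXiv:2612.34990.
\bibitem[CD09]{CD09} N. Chernov and D. Dolgopyat, \emph{The Galton board: limit theorems and recurrence}, J. Amer. Math. Soc. \textbf{22} (2009).
\bibitem[CFF02]{CFF02} F. Comets, R. Fern\'andez and P. A. Ferrari, \emph{Processes with long memory: regenerative construction and perfect simulation}, Ann. Appl. Probab. \textbf{12} (2002).
\bibitem[CFS82]{CFS82} I. P. Cornfeld, S. V. Fomin and Ya. G. Sinai, \emph{Ergodic theory}, Springer, 1982.
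\bibitem[DR04]{DR04} L. Desvillettes and V. Ricci, \emph{Non-Markovianity of the Boltzmann--Grad limit of a system of random obstacles in a given force field}, Bull. Sci. Math. \textbf{128} (2004).
\bibitem[EK86]{EK86} S. N. Ethier and T. G. Kurtz, \emph{Markov processes: characterization and convergence}, Wiley, 1986.
\bibitem[FOT11]{FOT11} M. Fukushima, Y. Oshima and M. Takeda, \emph{Dirichlet forms and symmetric Markov processes}, second edition, de Gruyter, 2011.
\bibitem[Gal72]{Gal72} G. Gallavotti, \emph{Rigorous theory of the Boltzmann equation in the Lorentz gas}, Nota interna 358, Istituto di Fisica, Universit\`a di Roma, 1972.
\bibitem[HRW15]{HRW15} A. Hening, D. Rizzolo and E. S. Wayman, \emph{The free path in a high velocity random flight process associated to a Lorentz gas in an external field}, arXiv:1503.02343.
\bibitem[Jan04]{Jan04} S. Janson, \emph{Large deviations for sums of partly dependent random variables}, Random Structures Algorithms \textbf{24} (2004).
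\bibitem[Lor05]{Lor05} H. A. Lorentz, \emph{The motion of electrons in metallic bodies}, Proc. Roy. Acad. Amsterdam \textbf{7} (1905).
\bibitem[LT20]{LT20} C. Lutsko and B. T\'oth, \emph{Invariance principle for the random Lorentz gas---beyond the Boltzmann--Grad limit}, Comm. Math. Phys. \textbf{379} (2020).
\bibitem[LT24]{LT24} C. Lutsko and B. T\'oth, \emph{Diffusion of the random Lorentz process in a magnetic field}, arXiv:2411.03984.
\bibitem[MW25]{MW25} K. Matthies and R. Winter, \emph{Improved geometric and recollision estimates for the invariance principle of the random Lorentz gas}, arXiv:2506.18539.
\bibitem[Now24]{Now24} D. Nowak, \emph{The Lorentz gas in a mean-field potential: weak coupling and diffusive regime}, arXiv:2411.04076.
\bibitem[RT99]{RT99} K. Ravishankar and L. Triolo, \emph{Diffusive limit of the Lorentz model with a uniform field starting from the Markov approximation}, Markov Process. Related Fields \textbf{5} (1999).
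\bibitem[Sp78]{Sp78} H. Spohn, \emph{The Lorentz process converges to a random flight process}, Comm. Math. Phys. \textbf{60} (1978).
\bibitem[T25]{T25} B. T\'oth, \emph{Semi-quenched invariance principle for the random Lorentz gas---beyond the Boltzmann--Grad limit}, arXiv:2501.00519.
\end{thebibliography}
\end{document}
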